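\documentclass[12pt]{amsart}

\usepackage{fullpage, amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Pm}{P^{\mathfrak m}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\Res}{Res}

\title{Circulant graphs with $c_2$ invariants of unbounded dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the 4-regular circulant graphs $C_n(1,k)$ with $k$ prime to $n$, other than the zigzags and the graphs $C_{2k+2}(1,k)$. We prove that the $c_2$ invariant of the decompletion of every such graph, taken in the Grothendieck ring, has dimension at least $n/25$. Consequently each of these graphs violates Kontsevich's conjecture, even in its quasi-polynomial form, and none has a mixed Tate motivic period. On a prime number of vertices the zigzag is the only 4-regular circulant with a polynomial point count. The same graphs disprove the loop-graded form of the coaction conjecture of Panzer and Schnetz. The proof applies fixed point theorems to the rotation of the graph.
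\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a connected 4-regular graph on $n$ vertices. Deleting a vertex leaves a \textbf{decompletion} $G$, which is a Feynman graph of $\phi^4$ theory with $\ell=n-2$ loops and $2\ell$ edges. When $\Gamma$ is vertex transitive we write $G=\widetilde{\Gamma}$. A connected graph with $\ell$ loops and $2\ell$ edges, with any vertex degrees, is \textbf{primitive} if each nonempty proper subgraph has more than twice as many edges as loops. Its \textbf{Kirchhoff polynomial} and its \textbf{Feynman period} are
\[
\Psi_G=\sum_T\prod_{e\notin T}a_e,\qquad P(G)=\int_{a_e\geq 0}\frac{\Omega}{\Psi_G^2}.
\]
Here $T$ runs over the spanning trees, and $\Omega$ always denotes the standard volume form of a projective space. The period has a motivic version $\Pm(G)$ \cite{BEK, Bnotes}.

Kontsevich asked whether the number $[\Psi_G]_q$ of zeros of $\Psi_G$ over $\mathbb{F}_q$ is a polynomial in $q$. Belkale and Brosnan \cite{BB} showed that in general it is not. The main tool for studying a particular graph is the following invariant of Schnetz \cite{SFq}, in the form given to it by Brown and Schnetz \cite{BS}.

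\begin{definition}
Let $[\Psi_G]$ be the class of the affine hypersurface $\Psi_G=0$ in the Grothendieck ring of varieties and let $\LL$ be the class of the affine line. The \textbf{$c_2$ invariant} is the class $c_2(G)$ modulo $\LL$, constructed in \cite{BS}, for which $[\Psi_G]\equiv c_2(G)\LL^2 \bmod \LL^3$.
\end{definition}

Counting points turns $c_2(G)$ into the familiar residues $c_2^{(p)}(G)$. We will instead apply the Hodge--Deligne polynomial $E(Y;s,t)$. The specialization $\varepsilon(Y)=E(Y;0,t)$ kills $\LL$ and has degree at most $\dim Y$. So $c_2(G)$ cannot be written as a combination of varieties of dimension less than $\deg\varepsilon(c_2(G))$.

\begin{definition}
For $2\leq k<n/2$ the \textbf{circulant graph} $C_n(1,k)$ has vertex set $\Z/n$, with $v$ joined to $v\pm1$ and $v\pm k$. The pair $(n,k)$ is \textbf{admissible} if $\gcd(n,k)=1$ and $3\leq k\leq (n-3)/2$.
\end{definition}

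Among the pairs with $\gcd(n,k)=1$ this excludes only the \textbf{zigzags} ($k=2$ or $n=2k+1$) and the graphs $C_{2k+2}(1,k)$. Admissible pairs exist precisely when $n\geq 10$ and $n\neq 12$.

\medskip

Yeats \cite{Y} observed that the circulants contain both the easiest $\phi^4$ graphs, the zigzags, and those which appear to be the hardest in the census \cite{Scensus}. For a fixed prime $p$ she found recurrences in $n$ for $c_2^{(p)}$ of several circulant families, and Chorney and Yeats \cite{CY} extended the method to general recursive families. One prime at a time, however, does not show what the geometry is or whether it really grows more complicated with $n$.

Most of what is known about the geometry concerns single graphs. Doryn \cite{Do} and Schnetz \cite{SFq} found quasi-polynomial counterexamples to Kontsevich's conjecture. Brown and Schnetz \cite{BS} found a K3 surface at 8 loops, and Brown and Doryn \cite{BD} showed that the Feynman form of that graph is not of Tate type. Schnetz and Yeats \cite{SY} reduced the $c_2$ invariant of an hourglass chain to a formula involving only its kernel. The computations in \cite{BSmod, Sgeo} suggest that geometries of ever larger dimension occur. We prove that they do, in every admissible circulant.

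\begin{thm}\label{main}
Let $(n,k)$ be admissible, $G=\widetilde{C_n}(1,k)$ and $\ell=n-2$. Then $G$ is primitive, and there is an integer $\delta$ with $n/25\leq\delta\leq 2n-15$ such that the following hold.
\begin{enumerate}
\item $\varepsilon(c_2(G))=\pm t^{\delta}$.
\item $[\Psi_G]_q$ is not a polynomial in $q$. This remains true if we omit finitely many characteristics and only use extensions of the residue fields of a given number field.
\item $\Pm(G)$ is nonzero of Hodge type $(2\ell-3,2\ell-3-\delta)$. In particular it is not a mixed Artin--Tate period, and so not a motivic multiple zeta value.
\item Some Galois conjugate of $\Pm(G)$ is not a linear combination of motivic periods of primitive graphs with at most $\ell$ loops, whatever their vertex degrees.
\end{enumerate}
\end{thm}

The number $\delta$ will be the dimension of a Calabi--Yau variety. When $n$ is prime, every 4-regular circulant is isomorphic to some $C_n(1,k)$. Zigzags have polynomial point counts \cite{BS}, so we obtain a classification.

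\begin{cor}
A decompleted 4-regular circulant whose completion has a prime number of vertices has a polynomial point count if and only if it is a zigzag.
\end{cor}

Part (4) disproves Scenario 2 of the coaction conjecture of Panzer and Schnetz \cite[Conjecture 1.3]{PS}. That scenario says that the reduced coaction takes $\phi^4$ periods with $\ell$ loops to periods of primitive graphs with fewer loops. Following a remark of Dupont, they had themselves pointed to non-polylogarithmic periods as a possible source of counterexamples.

The argument is arranged as follows. After the preliminaries, Section~\ref{lines sec} passes to position space, where the rotation of $C_n(1,k)$ acts on a variety $W$ of configurations of lines. Section~\ref{sym sec} shows that the singularities at the fixed points of the rotation are mild. This is the only place where singularities are computed. Section~\ref{fixed sec} uses the Lefschetz formula twice, first to control all the other singularities and then, because $\dim W$ is odd, to produce a holomorphic form. Sections~\ref{c2 sec} and \ref{period sec} carry the result back to $\Psi_G$ and to the period.

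\section{Preliminaries}

Varieties are over $\C$. We use the Deligne splitting $\bigoplus I^{p,q}$ of a mixed Hodge structure \cite{PSt}. It is compatible with morphisms and tensor products, and $\dim I^{p,q}=\dim I^{q,p}$. An element of $I^{p,q}$ has \textbf{type} $(p,q)$.

A rational $m$-form on an irreducible $m$-fold is \textbf{logarithmic} if it has at most simple poles on every smooth birational model. If $U$ is smooth of dimension $m$, then $F^mH^m(U)$ is the space of logarithmic forms which are regular on $U$. In particular, restriction to a smaller open set is injective on $F^m$. So the next definition is birational.

\begin{definition}
A nonzero rational $m$-form on an $m$-fold has \textbf{level} $\delta$ if it is logarithmic and its class, on a smooth open set where it is regular, has type $(m,m-\delta)$.
\end{definition}

\begin{lemma}\label{level lemma}
\mbox{}
\begin{enumerate}
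\item $\theta$ has level $\delta$ if and only if $\theta\wedge dt/t$ does, where $t$ is a new variable.
\item If $\theta$ has level $\delta$, so does each nonzero residue of $\theta$.
\item Let $Y$ be normal and projective of dimension $m$, with $\operatorname{div}\theta=-D$ for an effective $D$. Put $U=Y_{\mathrm{reg}}\smallsetminus D$. Then either $\theta$ is logarithmic and has a level, or $F^mH^m(U)=0$. The first case holds if $\theta$ has a simple pole on $Y$ whose residue is logarithmic.
\end{enumerate}
\end{lemma}

\begin{proof}
The residue of a logarithmic form is logarithmic, and the residue map is a morphism of mixed Hodge structures up to a Tate twist. This gives (2), and with the K\"unneth formula it gives (1). In (3), an element of $F^mH^m(U)$ is $h\theta$ with $h$ regular on $Y$, hence constant. So $F^m$ is zero or is spanned by $\theta$, and in the latter case it is a single $I^{m,q}$. A logarithmic residue is a nonzero class which lies in the top step of the Hodge filtration and in the image of $H^m(U)$. By strictness $F^m\neq0$.
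\end{proof}

Let $\varphi_1,\ldots,\varphi_r$ be functions vanishing at a point $x$ of a smooth variety, and let $T$ be the common kernel of their differentials at $x$. A \textbf{stress} is a vector $s$ with $\sum s_e\,d\varphi_e(x)=0$. Its \textbf{Hessian} is the Hessian of $\sum s_e\varphi_e$, restricted to $T$. Call $x$ \textbf{mild} if the $\varphi_e$ cut out a complete intersection of codimension $r$ with rational singularities at $x$.

\begin{lemma}\label{mild lemma}
Suppose that on some subspace of $T$ the Hessians of a basis of the stresses cut out a complete intersection with rational singularities at $0$. Then $x$ is mild. This holds in particular if there is no nonzero stress, or if the stresses form a line and the Hessian has rank at least $3$.

At a mild point, $\prod|\varphi_e|^{-2c}$ is locally integrable for all $c<1$. Also, the iterated residue of a volume form divided by $\prod\varphi_e$ is locally square integrable.
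\end{lemma}

\begin{proof}
Use a maximal set of equations with independent differentials to pass to a submanifold with tangent space $T$. The Hessians are the leading terms of the remaining equations. Now cut down to the given subspace and rescale the coordinates. Rational singularities pass from a Cartier divisor to the ambient space and to nearby fibres of a flat family \cite{El}, so $x$ is mild. By repeated inversion of adjunction \cite{Kw} the divisor $\prod\varphi_e=0$ is then log canonical at $x$, which is the first integrability statement. The second holds because the residue generates the dualizing sheaf of a rational singularity.
\end{proof}

Let a reductive group act with trivial generic stabilizer. An invariant top form $\hat\theta$ gives a top form $\theta$ on the quotient, by contraction with a basis of the Lie algebra.

\begin{lemma}\label{descent lemma}
Let $\pi:\hat Y\to Y$ be a good quotient whose general fibre is one free orbit, and let $w\geq0$ be a measurable function on $Y$. If $(w\circ\pi)|\hat\theta|^2$ is integrable near a point $x$ with closed orbit, then $w|\theta|^2$ is integrable near $\pi(x)$.
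\end{lemma}

\begin{proof}
Let $K$ be a small neighbourhood of $x$ and $B$ a small neighbourhood of the identity. Since the orbit of $x$ is closed, $\pi(K)$ is a neighbourhood of $\pi(x)$, by Luna's slice theorem and the Kempf--Ness theorem. A general orbit over $\pi(K)$ meets $BK$ in Haar measure at least that of $B$. Apply Fubini's theorem on $BK$.
\end{proof}

For an automorphism $g$ of finite order of a projective scheme $Y$, put
\[
\Lambda(g,Y)=\sum_i(-1)^i\operatorname{tr}\bigl(g\mid H^i(Y,\cO_Y)\bigr).
\]
By the Lefschetz formula of Baum, Fulton and Quart \cite{BFQ}, if $\Lambda(g,Y)\neq0$ then $g$ has a fixed point.

From now on $(n,k)$ is admissible, $\Gamma=C_n(1,k)$ and $V=\Z/n$. Write $N(v)$ for the set of neighbours of $v$, and $N[v]=N(v)\cup\{v\}$. Two vertices are \textbf{twins} if they have the same neighbours.

\begin{lemma}\label{graph lemma}
$\Gamma$ has no triangles and no twins. If $V=A\sqcup C\sqcup B$ with $|C|\leq4$ and no edge joins $A$ to $B$, then $|A|\leq 1$ or $|B|\leq1$. The graph $\widetilde\Gamma$ is primitive.
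\end{lemma}

\begin{proof}
A triangle requires $k=2$ or $n=2k+1$, and twins require $n=2k+2$.

Put $S=\{0,\pm1,\pm k\}$ and minimize $|A+S|-|A|$ over all $A$ such that $A$ and $V\smallsetminus(A+S)$ both have at least two elements. A theorem of Hamidoune \cite[Theorem 3]{Ha} says that if the minimum is at most $|S|-1=4$, then it is attained by a set of size $2$ or by a subgroup. A set of size $2$ has at least $5$ neighbours, as there are no triangles or twins. A subgroup which competes in the minimum has index at least $3$, so it has the two cosets of $\pm1$ as neighbours. If its order is at least $3$, this gives at least $6$ neighbours. So the minimum exceeds $4$, which is the second claim.

If $\widetilde\Gamma$ were not primitive, $\Gamma$ would have a cut of at most $4$ edges with at least two vertices on each side. A side with $m$ vertices has at least $2m-2$ edges and no triangle, so $m\geq7$. Removing one end of each cut edge now contradicts the second claim.
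\end{proof}

\section{$C_n(1,k)$ -- configurations of lines}\label{lines sec}

Let $\langle\,,\rangle$ be a nondegenerate symmetric form on $\C^6$ and let $Q\subset\PP^5$ be its quadric. By the Klein correspondence the points of $Q$ are the lines in $\PP^3$, and two points are orthogonal when the lines meet. We use the same letter for a point of $Q$ and a vector representing it. For an edge $e=uv$ put $\varphi_e=\langle x_u,x_v\rangle$. The volume form of $Q$ is homogeneous of degree $4$ and $\Gamma$ is 4-regular. Hence
\[
\hat\omega=\frac{\bigwedge_v\operatorname{vol}(x_v)}{\prod_e\varphi_e}
\]
is an $\SO_6$-invariant rational form on $Q^n$. It is the conformally invariant position space integrand, see \cite{Scensus}.

Let $X=Q^n/\!\!/\SO_6$ be the quotient for the symmetric polarization, and let $\omega$ be the induced top form. By Mumford's criterion \cite[\S4.4]{GIT}, a configuration is stable if and only if fewer than $n/2$ of its lines pass through any point or lie in any plane, and
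\[
\#\{v: x_v\text{ meets }L\}+\#\{v:x_v=L\}<n
\]
for every line $L$. As $n\geq10$, this fails only in codimension at least $2$. Five points which are pairwise nonorthogonal and have a nonsingular Gram matrix are fixed only by $\pm1$. Using two disjoint sets of five vertices, we see that $\SO_6/\pm1$ acts freely outside codimension $2$. Therefore $\operatorname{div}\omega=-D$, where $D$ is the ample $\mathbb{Q}$-Cartier divisor $\prod\varphi_e=0$.

The \textbf{rotation} $g:v\mapsto v+1$ acts on $X$ and fixes $\omega$. We need a component of
\[
I=\{x\in Q^n:\varphi_e=0\text{ for all }e\}
\]
which is preserved by $g$. We build it one vertex at a time, in the way that Lov\'asz, Saks and Schrijver \cite{LSS} build orthogonal representations. For $S\subseteq V$ let $\cU_S\subset Q^S$ be the set of configurations in which two distinct vertices are orthogonal exactly when they are adjacent. For $R\subseteq S$ write $x_R=\spn(x_v:v\in R)$.

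\begin{lemma}\label{tower lemma}
Let $S\neq V$.
\begin{enumerate}
\item $\cU_S$ is nonempty, irreducible and rationally connected. The equations of the edges inside $S$ have independent differentials at its general point.
\item Let $C\subseteq S$ with $|C|\leq4$, and suppose some $u\notin S$ has a neighbour outside $C$. Then $\cU_S$ dominates $\cU_C$, unless $C=N(a)$ for some $a\in S$, in which case it dominates $\cU_{N[a]}$.
\item Let $u\notin S$, let $R\subseteq N(u)\cap S$ with $|R|\leq3$, and let $w\in S\smallsetminus N(u)$. Then $x_w\notin x_R$ at a general point of $\cU_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Induct on $|S|$. For (1), choose $u\in S$ whose set $R$ of neighbours in $S$ has at most $3$ elements. The points indexed by $R$ are pairwise nonorthogonal, so their Gram matrix is nonsingular when $|R|$ is $2$ or $3$. In all cases $Q\cap x_R^\perp$ is an irreducible quadric of dimension $4-|R|\geq1$ which spans $x_R^\perp$. The set $\cU_S$ is open in this bundle of quadrics over $\cU_{S\smallsetminus u}$, and it is nonempty by (3) for $S\smallsetminus u$. This proves (1), using \cite{GHS} for rational connectedness. It also shows that forgetting a vertex with at most $3$ neighbours in $S$ is a dominant map.

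For (2), forget such vertices outside $C$ for as long as possible, ending with $C\sqcup A$. All neighbours of $A$ lie in $C\cup A$. The complement of $C\cup A$ contains $u$ and a neighbour of $u$. By Lemma~\ref{graph lemma}, $|A|\leq1$.

For (3), apply (2) to $C=R\cup\{w\}$. If $C=N(a)$, we have four general points of the cone $Q\cap x_a^\perp$, and these are independent. Otherwise $x_w$ is general in a quadric spanning $x_{R'}^\perp$, where $R'=R\cap N(w)$. For this to lie in $x_R$ we would need $|R|=3$ and $x_R^\perp=x_R$, but $x_R$ is nondegenerate.
\end{proof}

\begin{prop}\label{component prop}
There is a component $\hat W$ of $I$, of dimension $2n$ and preserved by $g$, with the following properties.
\begin{enumerate}
\item For each $v$, the projection of $\hat W$ to $\cU_{V\smallsetminus v}$ is dominant of degree $2$.
\item For each $d$, the general fibre of $\hat W$ over $\cU_{V\smallsetminus N[d]}$ is irreducible, and it depends only on the points at distance $2$ from $d$.
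\item A general point of $\hat W$ is stable with stabilizer $\pm1$, and the $d\varphi_e$ are independent there.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $d$ and a general point of $\cU_{V\smallsetminus N[d]}$. For $v\in N(d)$ put $R_v=N(v)\smallsetminus d$, and let $\pi_v$ be the orthogonal projection onto the nondegenerate 3-space $\Pi_v=x_{R_v}^\perp$. Given a general $x_d\in Q$, there are two choices for $x_v$. The discriminant is $\langle\pi_vx_d,\pi_vx_d\rangle$. Its divisor on $Q$ is the join of the conics in $\Pi_v$ and $\Pi_v^\perp$. This divisor is reduced and irreducible, and its singular locus determines the pair $\{\Pi_v,\Pi_v^\perp\}$.

Take $v\neq v'$ in $N(d)$. Since $R_v\neq R_{v'}$, Lemma~\ref{tower lemma}(3) gives $\Pi_v\neq\Pi_{v'}$. If $\Pi_v=\Pi_{v'}^\perp$, then $R_v$ would be completely joined to $R_{v'}$ and its vertices would be twins. So the four discriminants define four distinct prime divisors, and the resulting cover of $Q$ of degree $16$ is irreducible. These covers sweep out a component $\hat W_d$ of $I$, of dimension $2n$, on which the $d\varphi_e$ are generically independent.

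Now fix $v'\in N(d)$. For each other $v\in N(d)$, the space $\cU_{V\smallsetminus v'}$ dominates $\cU_{N[v]}$ by Lemma~\ref{tower lemma}(2). So the neighbours of $v$ generically have a nonsingular Gram matrix, and they allow only two positions for $x_v$. Thus $\cU_{V\smallsetminus v'}$ is generically finite over $\cU_{V\smallsetminus N(d)}$. Both have dimension $2n$, so $\cU_{V\smallsetminus v'}$ is birational to the subcover of degree $8$. It follows that $\hat W_d$ has degree $2$ over $\cU_{V\smallsetminus v'}$ and is the only component of $I$ which dominates it. Letting $v'$ vary, we also see that a general point of $\hat W_d$ lies in $\cU_V$.

Hence $\hat W_d=\hat W_{d'}$ whenever $d$ and $d'$ have a common neighbour. If $n$ is odd, all the $\hat W_d$ coincide. If $n$ is even, $\Gamma$ is bipartite and we must still prove $\hat W_0=\hat W_1$. On $\hat W_0$ the even points determine the odd points up to finitely many choices. By dimension, the even points are general points of $Q$.

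We claim that the four points indexed by $N(0)$ are generically independent on $\hat W_0$. Suppose not. Any three of them are independent, so their span $L$ is unchanged when one of them is replaced by its other choice. Therefore the 3-space $L$ contains all four planes $\Pi_v\cap x_0^\perp$. As $x_0$ is general, $\Sigma=\Pi_v+\Pi_{v'}$ has dimension $4$ and $L=\Sigma\cap x_0^\perp$. Varying $x_0$ shows that $\Sigma$ contains all four spaces $\Pi_v$, so all four spaces $x_{R_v}$ contain the plane $\Sigma^\perp$. Any six or fewer even points are independent, so the sets $R_v$ have two vertices in common. These are twins of $0$, which is a contradiction.

By the claim, and because their Gram matrix has rank at least $3$, the neighbours of $0$ allow finitely many positions for $x_0$. So $\hat W_0$ dominates $\cU_{V\smallsetminus 0}$ and equals $\hat W_1$. Let $\hat W$ be the common value of the $\hat W_d$. It is preserved by $g$ and satisfies (1) and (2).

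At a general point of $\hat W$ the lines are distinct and each meets only four others. No three are concurrent or coplanar, because $\Gamma$ has no triangle. We have $x_{N[v]}=x_v^\perp$, so the points span $\C^6$ and no line meets all the lines. Hence the point is stable. An element of its stabilizer multiplies $x_v$ by a scalar $t_v$, with $t_ut_v=1$ for distinct nonadjacent $u,v$. The complement of $\Gamma$ is connected and contains a triangle, so the element is $\pm1$.
\end{proof}

Let $W\subset X$ be the image of the semistable part of $\hat W$. It has dimension $2n-15$. At its general point, $D$ has normal crossings and $W$ is the intersection of all $2n$ branches. Let $\omega_W$ be the iterated residue of $\omega$ along $W$. The rotation permutes the edges in two $n$-cycles, which is an even permutation. Therefore
\begin{equation}\label{invariance}
g^*\omega_W=\omega_W.
\end{equation}

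\section{$C_n(1,k)$ -- symmetric configurations}\label{sym sec}

The closed orbit over a fixed point of $g$ in $X$ is preserved by $g$. So its points satisfy the hypothesis of the next proposition.

\begin{prop}\label{sym prop}
Let $x\in Q^n$ be semistable, and suppose that some $\gamma\in\SO_6$ takes the point $x_v$ to the point $x_{v+1}$ for every $v$. Then $x$ is mild for the set of those $\varphi_e$ which vanish at $x$.
\end{prop}

\begin{proof}
Choose the vectors $x_v=\gamma^vx_0$ for $v\in\Z$, and put $\kappa(v)=\langle x_0,x_v\rangle=\kappa(-v)$. By semistability the $x_v$ do not all lie in one isotropic subspace. Recall that $\SO_6$ preserves the two families of isotropic 3-spaces, and that two members of one family which share a plane are equal. We first show that
\begin{equation}\label{no collinear}
\text{if $i\in\{1,k\}$ and $\kappa(i)=0$, then $\kappa(2i)\neq0$.}
\end{equation}
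Otherwise $\Pi=\spn(x_{-i},x_0,x_i)$ is isotropic. If $\dim\Pi\leq2$ it is invariant under $\gamma^i$. If $\dim\Pi=3$ it shares a plane with $\gamma^i\Pi$, so it is again invariant. Since $i$ is prime to $n$, all the $x_v$ lie in $\Pi$, which is impossible.

A stress is an assignment of numbers $s_e$ to the vanishing edges such that
\[
\sum_{w\in N(v)}s_{vw}x_w=\lambda_vx_v\qquad\text{for all $v$,}
\]
for some scalars $\lambda_v$. The space $T$ consists of the families $\eta_v\in x_v^\perp/x_v$ with $\langle\eta_u,x_v\rangle+\langle x_u,\eta_v\rangle=0$ on the vanishing edges. The Hessian is
\[
\cH(\xi,\eta)=\sum_v\sum_{w\in N(v)}s_{vw}\langle\xi_v,\eta_w\rangle-\sum_v\lambda_v\langle\xi_v,\eta_v\rangle.
\]
By \eqref{no collinear}, if $\kappa(i)=0$ then $x_{-i},x_0,x_i$ are independent. So there is no nonzero stress unless $\kappa(1)=\kappa(k)=0$, which we now assume. The spaces $S_v=x_{N[v]}$ all have the same dimension, namely $3$, $4$ or $5$. In dimension $5$ there is no nonzero stress. Two cases remain.

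\medskip
\noindent\textbf{The spaces $S_v$ have dimension $3$.}
The plane $S_0/x_0$ has just two isotropic lines, spanned by $x_1$ and $x_{-1}$. So $x_k=ax_0+bx_i$ with $i=\pm1$ and $b\neq0$. Then $0=\langle x_k,x_{k+i}\rangle=ab\,\kappa(2)$, so $a=0$. Thus the configuration has period $h=\gcd(k-i,n)$. By \eqref{no collinear} we have $h\geq4$. Admissibility gives $m=n/h\geq3$ and $(h,m)\neq(4,3)$.

Represent all vertices in the residue class $j\in\Z/h$ by one vector $X_j$. The edges between the classes $j$ and $j+1$ form a cycle of length $2m$. Alternating signs on this cycle give a stress with $\lambda=0$, and these $h$ stresses are a basis. Restrict to the subspace of $T$ in which every vertex of class $j$ moves in the plane $E_j=\spn(X_{j-1},X_j,X_{j+1})^\perp/X_j$. Write $Z_j\in E_j^m$ for the motion of class $j$. Both $E_j$ and $E_{j+1}$ map isomorphically onto $\spn(X_j,X_{j+1})^\perp/\spn(X_j,X_{j+1})$, so the pairing between them is perfect. The $j$th Hessian is therefore a bilinear form $\cH_j(Z_j,Z_{j+1})$ of rank $r=2(m-1)$.

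We apply a criterion of Aizenbud and Avni \cite[Theorem 3.4]{AA}. Consider a polynomial map defined over a finitely generated field. Suppose that, over each $p$-adic field containing that field, it pushes Haar measure on the unit ball to a measure with continuous density. Then it is flat at $0$ and its fibre has rational singularities there. It suffices to show that the Fourier transform
\[
J(s)=\int_{\|Z\|\leq1}\mathbf{e}\Bigl(\sum_js_j\cH_j(Z_j,Z_{j+1})\Bigr)\,dZ
\]
is absolutely integrable, where $\mathbf{e}$ is a nontrivial additive character.

Put $\mu=\lfloor(h-1)/2\rfloor$ and $M=\{0,2,\ldots,2\mu-2\}$. Integrating over $Z_j$ for $j\in M$ imposes the condition that the linear form $s_j\cH_j(\cdot,Z_{j+1})+s_{j-1}\cH_{j-1}(Z_{j-1},\cdot)$ lie in a fixed lattice. Bound the remaining character by $1$ and integrate over $Z_{2\mu-1},\ldots,Z_3,Z_1$ in that order. Since $2\mu<h$, each of these appears in only one remaining condition when its turn comes. So
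\[
|J(s)|\leq C\prod_{j\in M}\max(1,|s_j|)^{-r}.
\]
Take the geometric mean over the $h$ translates of $M$. This gives the bound $C\prod_j\max(1,|s_j|)^{-r\mu/h}$. If $h\geq5$ then $\mu/h\geq1/3$ and $r\geq4$. If $h=4$ then $\mu/h=1/4$ and $r\geq6$. In both cases $r\mu/h>1$, so $J$ is integrable. By Lemma~\ref{mild lemma}, $x$ is mild.

\medskip
\noindent\textbf{The spaces $S_v$ have dimension $4$.}
Assume there is a nonzero stress. Modulo $x_v$ there is one relation among the four neighbours of $v$, and the set of steps which it involves is independent of $v$. By \eqref{no collinear} this set contains one of $\pm1$ and one of $\pm k$. Looking at both ends of the stressed edges shows that it contains all four. So the stress $s$ is unique up to scale and is nonzero on every edge. We must show that $\cH$ has rank at least $3$.

Write $S_0^\perp=\spn(x_0,\xi_0)$ and $\xi_v=\gamma^v\xi_0$. Moving only $x_v$, in the direction $\xi_v$, gives an element of $T$, which we also call $\xi_v$. Let $T_0$ be the span of these $n$ elements. If $\lambda_0\langle\xi_0,\xi_0\rangle\neq0$, then four pairwise nonadjacent vertices give rank at least $4$. Otherwise the matrix of $\cH$ on $T_0$ has zero diagonal. If it is nonzero, every row has between $2$ and $4$ nonzero entries, so its rank is at least $n/4>2$.

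We may therefore assume that $\cH$ vanishes on $T_0$. Then $S_v^\perp$ and $S_w^\perp$ are orthogonal for adjacent $v$ and $w$. If $\xi_0$ were isotropic, then $\Pi=S_0^\perp+S_1^\perp$ would be isotropic and would share the plane $S_1^\perp$ with $\gamma\Pi$. It would be $\gamma$-invariant, which is impossible. So $\langle\xi_0,\xi_0\rangle\neq0$ and $\lambda=0$.

Sending $\eta$ to the flow $s_{vw}\langle\eta_v,x_w\rangle$ identifies $T/T_0$ with the cycle space of $\Gamma$. So $L_v=\cH(\xi_v,\cdot)$ is a linear form on the cycle space, and as such it does not depend on the scale of $s$. If the $L_v$ span a space of dimension at least $2$, then $\cH$ has rank at least $4$. We show that they do. Let $\square_u$ be the oriented cycle $u,\ u+1,\ u+1+k,\ u+k$.

First, $L_0(\square_1)\neq0$. By admissibility, $\square_1$ meets $N[0]$ only in the vertex $1$. So $L_0(\square_1)=s_{01}\langle\xi_0,\eta_1\rangle$, where $\eta_1^\perp$ meets $S_1$ in $\spn(x_0,x_1,x_{1-k})$. We know that $\xi_0\in S_1$. If $\xi_0=ax_0+bx_1+cx_{1-k}$, then $\langle\xi_0,\xi_0\rangle=2a\langle x_0,\xi_0\rangle=0$, which is false.

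Second, we construct a reflection. A vector orthogonal to all the $x_v$ lies in $S_0^\perp\cap S_1^\perp$. It is isotropic, hence a multiple of $x_0$, hence zero by \eqref{no collinear}. So the $x_v$ span $\C^6$, we have $\gamma^n=\pm1$, and $\rho:x_v\mapsto x_{-v}$ is an isometry. Since $\gamma$ has finite order and a cyclic vector, its eigenvalues are distinct. They are closed under inversion and have product $1$, so none is $\pm1$. Thus $\rho$ exchanges the eigenlines in pairs and has trace $0$. It then has trace $-2$ on $x_0^\perp/x_0$, so its fixed space there is the line spanned by $x_1+x_{-1}$. The line spanned by $\xi_0$ is $\rho$-invariant. It is a different line, because $\xi_0$ is orthogonal to $x_1$. So $\rho\xi_0=-\xi_0$ modulo $x_0$.

The symmetries $\gamma$ and $\rho$ now give
\[
L_{v+1}(\square_{u+1})=L_v(\square_u),\qquad L_0(\square_{-u-1-k})=-L_0(\square_u).
\]
Suppose the $L_v$ are all proportional. The first identity gives $L_0(\square_u)=C\chi^u$ with $C\neq0$ and $\chi^n=1$. The second gives $\chi^{2u+1+k}=-1$ for every $u$. So $\chi=-1$, and both $k$ and $n$ are even. This contradicts $\gcd(n,k)=1$.
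\end{proof}

\section{$C_n(1,k)$ -- the fixed point argument}\label{fixed sec}

\begin{prop}\label{log prop}
The pair $(X,D)$ is log canonical. Hence $\omega$ is logarithmic and has a level $\delta$.
\end{prop}

\begin{proof}
We use an invariant multiplier ideal, an idea which goes back to Nadel \cite{Na}. Lemma~\ref{descent lemma} shows that $X$ is Kawamata log terminal (klt). As $-K_X$ is ample, $H^i(X,\cO_X)=0$ for $i>0$. Take a rational $0<c<1$, and let $Y\subset X$ be the subscheme defined by the multiplier ideal $\mathcal{J}$ of $(X,cD)$. It is preserved by $g$. By Proposition~\ref{sym prop} and Lemmas~\ref{mild lemma} and \ref{descent lemma}, the pair $(X,cD)$ is klt at each fixed point of $g$. So $g$ has no fixed point on $Y$.

On the other hand $-(K_X+cD)$ is ample, so Nadel vanishing gives $H^i(X,\mathcal{J})=0$ for $i>0$. If $Y$ were nonempty, $\cO_Y$ would have only the constants as cohomology, and $\Lambda(g,Y)$ would be $1$. So $Y$ is empty for all $c<1$. The last claim follows from Lemma~\ref{level lemma}(3).
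\end{proof}

\begin{prop}\label{growth prop}
$n/25\leq\delta\leq2n-15$.
\end{prop}

\begin{proof}
Take a $g$-equivariant divisorial log terminal (dlt) modification of $(X,D)$ which is an isomorphism over the general point of $W$ \cite{Ko, Pr}. The strict transform $Z$ of $W$ is a stratum of the boundary. By adjunction \cite[\S4.2]{Ko} it is normal with rational singularities, the divisor $\Delta=-\operatorname{div}\omega_W$ is effective and reduced, and $(Z,\Delta)$ is dlt.

A minimal stratum $Z_0$ of $(Z,\Delta)$ has canonical singularities and trivial canonical class. The residue of $\omega$ on $Z_0$ is a nonzero holomorphic top form on a resolution. By Lemma~\ref{level lemma}(2),
\[
\delta=\dim Z_0\leq 2n-15.
\]

\medskip
\noindent\textbf{There is a holomorphic form of positive degree.}
Suppose $H^i(Z,\cO_Z)=0$ for all $i>0$. Multiplication by $\omega_W$ identifies $\cO_Z(-\Delta)$ with the dualizing sheaf, and this is equivariant by \eqref{invariance}. By Serre duality the only cohomology of this sheaf is a trivial representation in degree $2n-15$. The sequence $0\to\cO_Z(-\Delta)\to\cO_Z\to\cO_\Delta\to0$ gives
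\[
\Lambda(g,\Delta)=1-(-1)^{2n-15}=2.
\]
So $g$ fixes a point of $\Delta$. The form $\omega_W$ has a pole through this point, so it is not square integrable near the image of the point in $W$. But the image is a fixed point of $g$. This contradicts Proposition~\ref{sym prop} and Lemmas~\ref{mild lemma} and \ref{descent lemma}. Hence a resolution of $Z$ carries a nonzero holomorphic $r$-form $\vartheta$ with $r>0$.

\medskip
\noindent\textbf{The degree $r$ is at most $\delta$.}
The form $\vartheta$ is pulled back from the base of the maximal rationally connected fibration of $Z$. This base is not uniruled \cite{GHS}. Koll\'ar and Xu \cite[Proposition 19]{KX} prove that if a dlt log Calabi--Yau pair dominates a non-uniruled variety, then so does each boundary component of coefficient $1$. Applying this down a chain of strata, $Z_0$ dominates the base. So $r\leq\dim Z_0$.

\medskip
\noindent\textbf{The degree $r$ is at least $n/25$.}
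Pull $\vartheta$ back to a smooth projective model of $\hat W$. By Proposition~\ref{component prop}(1), each vertex $v$ gives a birational involution $\iota_v$ of $\hat W$ which moves only $x_v$. The quotient is birational to $\cU_{V\smallsetminus v}$. This is rationally connected, so it has no holomorphic forms of positive degree. Therefore $\iota_v^*\vartheta=-\vartheta$ for every $v$.

A ball of radius $3$ in $\Gamma$ has at most $25$ vertices. So we can choose vertices $d_1,\ldots,d_m$ at mutual distance at least $4$, with $m\geq n/25$. Forget all the sets $N[d_j]$. By Proposition~\ref{component prop}(2), the general fibre of this projection of $\hat W$ is a product $F_1\times\cdots\times F_m$ of irreducible varieties. Filter forms by the number of differentials coming from the base. The first nonzero graded piece of $\vartheta$ gives a nonzero holomorphic form of degree at most $r$ on a smooth projective model of this product.

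For $v\in N(d_j)$, the involution $\iota_v$ acts only on $F_j$ and changes the sign of this form. So every K\"unneth component has positive degree on every factor. Hence $r\geq m$.
\end{proof}

\section{$\widetilde{C_n}(1,k)$ -- the $c_2$ invariant}\label{c2 sec}

Let $G$ be any primitive graph with $\ell\geq3$ loops. It has a 3-valent vertex $v$, with edges $1,2,3$ leading to $v_1,v_2,v_3$. The graph $H=G\smallsetminus v$ has $\ell$ vertices and $2\ell-3$ edges, and each of its subgraphs with $m\geq2$ vertices has at most $2m-3$ edges. So $H$ is 2-connected, and by Laman's theorem \cite{La} it is generically infinitesimally rigid in the plane.

Put $f_0=\Psi_H$. For $i=1,2,3$ let $f_i$ be the sum of $\prod_{e\notin F}a_e$ over the spanning forests $F$ of $H$ with two trees which separate $v_i$ from the other two neighbours of $v$. Define $f_{123}$ in the same way with three trees, one containing each $v_i$. By \cite[\S3.2]{BS},
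\begin{gather}
\Psi_G=f_0(a_1a_2+a_1a_3+a_2a_3)+(f_2+f_3)a_1+(f_1+f_3)a_2+(f_1+f_2)a_3+f_{123},\label{structure}\\
f_0f_{123}=f_1f_2+f_1f_3+f_2f_3,\label{dodgson}
\end{gather}
and $c_2(G)$ is the class of the affine variety $f_0=f_3=0$. The product $f_0f_i$ has degree $2\ell-3$ in $2\ell-3$ variables. So
\[
\theta_i=\frac{\Omega}{f_0f_i}
\]
is a rational top form on $\PP^{2\ell-4}$.

\begin{prop}\label{bridge prop}
For $G=\widetilde{C_n}(1,k)$, each $\theta_i$ has level $\delta$.
\end{prop}

\begin{proof}
It is enough to treat $\theta_3$. Write $\theta\approx\theta'$ if two forms agree up to birational maps, nonzero constants and factors $dt/t$. This relation preserves the level. We often use that, for independent linear forms $l_1,\ldots,l_r$ on $\PP^{r-1}$,
\begin{equation}\label{simplex}
\frac{\Omega}{l_1\cdots l_r}=\pm\frac{1}{\det(l_1,\ldots,l_r)}\bigwedge_{i>1}d\log\frac{l_i}{l_1}.
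\end{equation}
Orient the edges. For a function $y$ on the vertices, write $y_e$ for its difference along $e$.

\medskip
\noindent\textbf{A residue of $\omega$.}
Fix the point of $Q$ attached to the deleted vertex. The points not orthogonal to it are matrices $x_u=\left(\begin{smallmatrix}y_u&q_u\\z_u&q'_u\end{smallmatrix}\right)$. Its stabilizer acts by translations and by left and right multiplication. The form $\omega$ is induced by $\prod_ud^4x_u/\prod_{e\in G}\det x_e$.

Take the residue along the divisor of the edge $vv_1$. A general point of this divisor has a representative with
\[
x_{v_1}=0,\quad (y_v,z_v)=(0,0),\quad(y_{v_2},z_{v_2})=(1,0),\quad(y_{v_3},z_{v_3})=(0,1),\quad q_{v_2}=0,
\]
which is unique up to a common scaling of the second columns. These normalizations have constant Jacobians. For the second one, note that if the first column of $x_v$ is $t$ times the second, then the residue of $d^4x_v/\det x_v$ is $\pm dt\,dq_v\,dq_v'$, and a column operation translates $t$.

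The other $2\ell-1$ denominators $l_e=y_eq_e'-z_eq_e$ are linear forms on the $\PP^{2\ell-2}$ of second columns. The variables $q_v,q_v'$ occur only for the edges $vv_2$ and $vv_3$, with determinant $\pm1$. Let $C(y,z)$ be the determinant of the forms $l_e$, $e\in H$, in the remaining variables. It is nonzero by Laman's theorem. By \eqref{simplex} the residue is $\approx dy\,dz/C(y,z)$, so this form has level $\delta$.

We have $C(y+tz,z)=C(y,z)$, by the unipotent substitution
\[
(q,q')\mapsto(q-tq'+tq'_{v_2}y,\ q'+tq'_{v_2}z).
\]
So we can multiply by $dt/(t(t-1))$ and absorb $t$ into $y$ as the value $y_{v_3}$. Let $M$ be the space of functions on the vertices of $H$ which vanish at $v_1$ and $v_2$. We conclude that
\[
\Theta=\frac{dy\wedge\Omega_z}{y_{v_3}(y_{v_3}-1)\,C(y,z)}
\]
has level $\delta$. Here $z\in\PP(M)$, and $y$ is subject only to $y_{v_1}=0$ and $y_{v_2}=1$.

\medskip
\noindent\textbf{Exchanging two variables.}
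Let $j$ range over the cycle space of $H$, which like $M$ has dimension $\ell-2$. For $z,q\in M$ put
\[
\tau(j,z,q)=\sum_{e\in H}\frac{j_ez_eq_e}{y_e}.
\]
Divide each $l_e$ by $y_e$ and sum around a basis of cycles to eliminate $q'$. This gives $C(y,z)=\pm\det\tau(\cdot,z,\cdot)\prod_e y_e$. Let $\mathbf{1}_u$ be the standard basis of $M$ and consider
\[
\frac{dy\wedge\Omega_j\wedge\Omega_z}{y_{v_3}(y_{v_3}-1)\prod_ey_e\prod_u\tau(j,z,\mathbf{1}_u)}.
\]
Applying \eqref{simplex} in $j$ shows that this is $\approx\Theta$. Applying it in $z$ shows that it is $\approx\Theta'$, where
\[
\Theta'=\frac{dy\wedge\Omega_j}{y_{v_3}(y_{v_3}-1)\,\det\tau(j,\cdot,\cdot)\prod_ey_e}.
\]
This requires the last determinant to be nonzero, which the next step shows.

\medskip
\noindent\textbf{A residue of $\theta_3$.}
Pass to the conductances $w_e=1/a_e$ and put $K_i=f_i\prod_e w_e$. Then $\theta_3=\pm\Omega/(K_0K_3)$. Let $y$ be the potential with $y_{v_1}=0$ and $y_{v_2}=1$ which is harmonic at the other vertices, and let $j_e=w_ey_e$ be the current. By the matrix tree theorem, the Laplacian restricted to $M$ has determinant $K'=K_1+K_2$. The total current between $v_1$ and $v_2$ is $J=K_0/K'$, and $y_{v_3}=K_1/K'$.

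Since $H$ is 2-connected, $K_0$ is irreducible, and $K'$, $K_1$, $K_2$ and all the $K'y_e$ are nonzero polynomials of smaller degree. So $(y,j)$ are coordinates at the general point of $K_0=0$. From $y_e\,dw_e=dj_e-w_e\,dy_e$, the Jacobian of $w$ with respect to these coordinates is $\pm K'/\prod_e y_e$.

On $K_0=0$ we have $J=0$, so $j$ is a cycle and $K'=\det\tau(j,\cdot,\cdot)$. There \eqref{dodgson} gives $K_3=K'y_{v_3}(y_{v_3}-1)$. Hence $\theta_3$ has a simple pole along $f_0=0$, with residue $\pm\Theta'$. This residue has level $\delta$. By parts (3) and (2) of Lemma~\ref{level lemma}, so does $\theta_3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, parts (1) and (2)]
Put $m=2\ell-4$. Let $f$ be a nonconstant homogeneous polynomial, with reduced zero set $Y\subset\PP^m$. The affine zero set has class $[f]=1+(\LL-1)[Y]$, so $\varepsilon([f])=\varepsilon(\PP^m\smallsetminus Y)$. The map $H^i(Y,\cO_Y)\to\operatorname{Gr}_F^0H^i(Y)$ is surjective \cite[\S6.1]{Ko}. If $\deg f\leq m$, then $\cO_Y$ has no higher cohomology, so $\varepsilon([f])=0$. This applies to $f_0$ and $f_3$.

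For $f=f_0f_3$, the sheaf $\cO_Y$ can have higher cohomology only in degree $m-1$. So only $\operatorname{Gr}_F^0H_c^m(\PP^m\smallsetminus Y)$ contributes to $\varepsilon([f])$. It is dual to $F^mH^m(\PP^m\smallsetminus Y)=\C\theta_3$, so it is a line of type $(0,\delta)$. As $c_2(G)=[f_0]+[f_3]-[f_0f_3]$, we get $\varepsilon(c_2(G))=\pm t^\delta$.

It follows that the Hodge--Deligne polynomial of $\Psi_G=0$ contains the monomial $\pm s^2t^{2+\delta}$. Katz \cite{Ka} proves the following. If a scheme over a finitely generated subring $R\subset\C$ has its point count given by one polynomial over all finite fields admitting a map from $R$, then its Hodge--Deligne polynomial is a polynomial in $st$. Since $\delta>0$, this proves (2).
\end{proof}

\section{$\widetilde{C_n}(1,k)$ -- periods}\label{period sec}

We work in Brown's ring of motivic periods for the Hodge realization \cite[\S\S2--3]{Bnotes}. A relation in any finer theory of motives implies the same relation there. Its elements are matrix coefficients $[M,\eta,\sigma]$. After tensoring with $\C$, the ring is a union of mixed Hodge structures, and each map $\eta\mapsto[M,\eta,\sigma]$ is a morphism. The Galois conjugates of an element span a mixed Hodge substructure.

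Let $\psi$ be a rational function over $\mathbb{Q}$ on a torus, whose denominator $F$ has positive coefficients. Take a smooth projective toric compactification $P$ whose fan refines the normal fan of the Newton polytope of $F$, and let $B$ be its boundary. The closure $Y$ of $F=0$ misses the closure $\sigma$ of the positive orthant. If $\psi$ vanishes along $B$, then $\psi\bigwedge da_e/a_e$ is regular on $P\smallsetminus Y$. Together with $\sigma$ it defines a motivic period $[\psi]$ of $H^{\dim P}(P\smallsetminus Y,B\smallsetminus Y)$. By functoriality, $[\psi]$ is unchanged by refining the fan or by multiplying $F$ by another such polynomial. The blow-up of \cite{BEK} is one such compactification. So, with one edge variable of $H$ set to $1$,
\[
\Pm(G)=\Bigl[\prod_ea_e/\Psi_G^2\Bigr].
\]

Suppose the numerator of $\psi$ also has positive coefficients. Then $\psi$ vanishes along $B$ if and only if it tends to $0$ along every nontrivial one-parameter subgroup, and this holds if and only if the integral converges. Now suppose instead that there is one exceptional direction, in which only $a_i$ tends to $0$ and $\psi$ has a finite limit. Then $\psi\bigwedge_{e\neq i}da_e/a_e$ is regular, and it restricts to zero on every boundary divisor except $a_i=0$. Stokes' formula in relative cohomology gives
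\begin{equation}\label{stokes}
[-a_i\,\partial\psi/\partial a_i]=[\psi|_{a_i=0}].
\end{equation}

\begin{lemma}\label{three terms}
Let $G$ be any primitive graph with $\ell\geq3$ loops. Then $\Pm(G)$ is a sum of three motivic periods of the above kind in dimension $2\ell-3$. Their forms are $\eta_i=\pm d\log u_i\wedge\theta_i$ for certain rational functions $u_i$.
\end{lemma}

\begin{proof}
Put $\beta_i=f_0a_i+f_i$. By \eqref{structure} and \eqref{dodgson}, $f_0\Psi_G=\beta_1\beta_2+\beta_1\beta_3+\beta_2\beta_3$. Euler's identity gives
\[
\frac{\prod_ea_e}{\Psi_G^2}=-\sum_{i=1}^3a_i\frac{\partial\psi_i}{\partial a_i},\qquad
\psi_i=\frac{\prod_ea_e}{\Psi_G^2}+\frac{f_i\prod_{e\neq i}a_e}{f_0\Psi_G^2}.
\]
The region where all $\beta_i\geq f_i$ is swept out by scaling its three faces by factors at least $1$. Integrating over the scale expresses $P(G)$ as the sum of the integrals of the positive functions $\psi_i|_{a_i=0}$. So these integrals converge. The second term of $\psi_i$ is at most its value at $a_i=0$, and it tends to $0$ as $a_i\to\infty$. Hence \eqref{stokes} applies, and $\Pm(G)=\sum_i[\psi_i|_{a_i=0}]$.

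Take $i=3$; the other terms are the same after relabelling. At $a_3=0$ we have $\Psi_G=A_1a_1+A_0$, with
\[
A_1=f_0a_2+f_2+f_3,\qquad A_0=(f_1+f_3)a_2+f_{123}.
\]
Apply \eqref{stokes} in $a_1$ to the function $f_3\prod_{e\neq1,3}a_e/\bigl(f_0A_1(A_1a_1+A_0)\bigr)$. This is justified in the same way. The resulting form is $\eta_3=f_3\,da_2\wedge\Omega/(f_0A_1A_0)$. By \eqref{dodgson}, the derivative of $\log(A_1/A_0)$ in $a_2$ is $-f_3^2/(A_1A_0)$. So $\eta_3=\pm d\log(A_1/A_0)\wedge\theta_3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, parts (3) and (4)]
First let $G$ be any primitive graph with $\ell\geq3$ loops, and put $w=2\ell-3$. Let $M_i$ be the relative cohomology group containing $\eta_i$. Its types $(p,q)$ satisfy $p,q\leq w$. Restrict it to $H^w(U)$, where $U$ is a small open subset of the torus. This map is injective on $F^w$, since the boundary has dimension $w-1$. By Hodge symmetry its kernel has no type $(w,q)$ and no type $(p,w)$. On $U$, the class of $\eta_i$ is the product of a class of type $(1,1)$ with the class of $\theta_i$.

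For $G=\widetilde{C_n}(1,k)$, the form $\eta_i$ is logarithmic by Proposition~\ref{bridge prop}, so it lies in $F^wM_i$. Its restriction has type $(w,w-\delta)$, and by injectivity so does $\eta_i$. Thus $\Pm(G)$ has type $(w,w-\delta)$. It is nonzero because $P(G)>0$. Mixed Artin--Tate periods involve only the types $(p,p)$, and so (3) follows.

For an arbitrary primitive $G$, apply Lemma~\ref{level lemma}(3) to $\theta_i$ on $\PP^{w-1}$. Either $\theta_i$ lies in $F^{w-1}$, or $F^{w-1}=0$ and by symmetry no type $(p,w-1)$ occurs. In both cases $\theta_i$ has no component of type $(p,w-1)$ with $p<w-1$. Hence $\eta_i$, and with it $\Pm(G)$, has no component of type $(p,w)$ with $p<w$. The same holds for primitive graphs with fewer loops, since their types are all smaller than $w$.

But the Galois conjugates of $\Pm(\widetilde{C_n}(1,k))$ span a mixed Hodge structure in which the type $(w,w-\delta)$ occurs. So the type $(w-\delta,w)$ occurs too, and some conjugate has a nonzero component of this type. This proves (4).
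\end{proof}

\section{Conclusion}

The symmetry of the admissible circulants is what allows us to prove that they are difficult. It reduces the study of all the singularities to a few homogeneous configurations, and it then prevents $W$ from being rationally connected. The triangles of the zigzags and the twins of $C_{2k+2}(1,k)$ are exactly the features which Section~\ref{lines sec} has to exclude.

Several things are not proved here. When $\gcd(n,k)>1$ there are further symmetric configurations, in which whole cycles collapse, and we have not analysed them. The bound $\delta\geq n/25$ is probably far from sharp, and we expect that $\delta=2n-15$. Theorem~\ref{main} does not say at which primes the residue $c_2^{(p)}$ is nonzero. To deduce from part (3) that the real number $P(G)$ is not a multiple zeta value, one needs the period conjecture. Finally, part (4) uses the reductive part of the Galois group and a bound on the loop order. It does not decide Scenario 1 of \cite{PS}, which has no such bound, nor any version of the conjecture for the unipotent radical alone.

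\end{document}
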